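\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\st}[1]{\par\medskip\noindent\textbf{#1}}
\newcommand{\pf}[1][Proof:]{\par\smallskip\noindent\emph{#1} }
\newcommand{\done}{\hfill$\blacksquare$\par\medskip}
\newcommand{\cS}{\mathcal S}
\newcommand{\cN}{\mathcal N}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title{The threshold for blowup for supercritical wave equations\\ in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We study spherically symmetric solutions of $\Phi_{tt}-\Delta\Phi=|\Phi|^{p-1}\Phi$ in three space dimensions for every $p>5$. We prove that the $n$-th self-similar solution has exactly $n$ unstable modes apart from time translation. Near the first excited solution, we prove that its codimension-one stable manifold separates scattering from ODE blowup and that near-threshold solutions obey universal power laws. This establishes the picture of critical behavior found numerically by Bizo\'n, Chmaj and Tabor.
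\end{abstract}

\subsection*{1. Introduction}

For many nonlinear wave equations small data disperse and large data blow up, so one would like to know what lies in between. Since the work of Choptuik on gravitational collapse \cite{ch}, simulations of supercritical equations have repeatedly suggested the same answer. The threshold is the stable manifold of a self-similar solution with one unstable mode, and the growth rate of this mode determines power laws which do not depend on the data \cite{kha}.

We prove that this is what happens for spherically symmetric solutions of
\begin{equation}\label{eq}
\Box\Phi:=\Phi_{tt}-\Delta\Phi=N(\Phi),\qquad N(\Phi)=|\Phi|^{p-1}\Phi,\qquad x\in\mathbb R^3,\quad r=|x|,
\end{equation}
where $p>5$ is any real number. Throughout the paper
\[
\alpha=\frac2{p-1}\in\Bigl(0,\frac12\Bigr),\qquad k=1-\alpha,\qquad \beta=1-2\alpha .
\]
A self-similar solution has the form $(T-t)^{-\alpha}u(\rho)$, where $\rho=r/(T-t)$ and
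\begin{equation}\label{ss}
(1-\rho^2)u''+\Bigl(\frac2\rho-2(1+\alpha)\rho\Bigr)u'-\alpha(1+\alpha)u+u^p=0 .
\end{equation}
The constant $u_0=b_0$, with $b_0^{p-1}=\alpha(1+\alpha)$, gives the ODE blowup. The singular solution $u_\infty=b_\infty\rho^{-\alpha}$, with $b_\infty^{p-1}=\alpha k$, gives the static solution $\Phi_\infty=b_\infty r^{-\alpha}$. For each $n\ge1$ there is a positive even solution $u_n$, analytic in a neighborhood of $[-1,1]$, such that $u_n-u_\infty$ has exactly $n+1$ zeros in $(0,1)$. This was proved by Bizo\'n, Maison and Wasserman \cite{bmw} for odd $p\ge7$ and by Dai and Duyckaerts \cite[Theorem~1.1]{dd} for all $p>5$. Below, $u_n$ denotes any solution with these properties.

The construction in \cite{bmw} was motivated by two numerical discoveries of Bizo\'n, Chmaj and Tabor \cite{bct}. They found that $u_n$ has $n$ unstable modes besides the one which shifts $T$. They also found, for $p=7$, that marginal data approach $u_1$ and then either disperse or blow up like $u_0$.

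The stability of $u_0$ has since been proved by Donninger and Sch\"orkhuber \cite{ds}, and in all dimensions by Ostermann \cite{o}. For excited profiles Kim \cite{kim} proved stability, without symmetry, up to a finite but undetermined codimension. Codimension-one stability is known for explicit profiles of the cubic equation in seven dimensions \cite{gs} and of the quadratic equation in nine \cite{cgs}. In those papers the threshold property is left as a conjecture, supported in the cubic case by the simulations in \cite{gms}. For the critical power $p=5$, where the threshold solution is static, see Krieger, Nakanishi and Schlag \cite{kns}.

Our aim is to prove both observations of \cite{bct}. Theorem~1 gives the number of unstable modes for all $n$ and all $p>5$. Theorem~2, the main result, describes the evolution of all data in an open set around the data of $u_1$. A $C^1$ hypersurface of these data blows up with profile $u_1$. On one side of it solutions are global and scatter, and on the other side they blow up with profile $u_0$. Let $\lambda_1>1$ be the unstable eigenvalue of $u_1$ and let $s$ be the signed distance to the hypersurface. Then the maximum of a scattering solution grows like $|s|^{-\alpha/\lambda_1}$, and on the other side the blowup time is advanced by a multiple of $s^{1/\lambda_1}$.

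There are two difficulties. The profiles are not explicit, and the eigenvalue problem is not self-adjoint in the strip $0\le\re\lambda\le k$. We handle this strip by an integral identity in the spirit of Klaus and Shaw \cite{ks}, which needs only one pointwise inequality for the profile. Moreover, solutions must be followed after they leave the neighborhood of $u_1$. For this we use the positivity of the fundamental solution, as in John \cite{j}. Comparison with static solutions was used by Beceanu and Soffer \cite{bs}. The idea of bounding the gradient by a positive solution of the linearized equation comes from Caffarelli and Friedman \cite{cf}.

In section~2 we prove the inequality for the profiles, and in section~3 we count the modes. Section~4 sets up the dynamics in the past light cone. In section~5 we state the main theorem and reduce it to the study of two special solutions. Blowup is proved in section~6, scattering in section~7, and the power laws in section~8.

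\subsection*{2. Bounds on the profiles}

Fix $n\ge1$, write $u=u_n$, and put
\[
v=\rho^\alpha u,\qquad g=\frac{v^{p-1}}\alpha,\qquad z=-\frac{\rho u'}{\alpha u},\qquad \zeta=\sqrt{1-\rho^2}\,(1-z).
\]
Then $\rho v'=\alpha(1-z)v$, and equation (\ref{ss}) becomes
\begin{equation}\label{gz}
\rho g'=2(1-z)g,\qquad (1-\rho^2)\rho z'=g-z(1-\alpha z)-\rho^2(1-z)(1+\alpha-\alpha z).
\end{equation}
The solution $u_\infty$ corresponds to $(g,z)=(k,1)$. At $\rho=1$ we get
\begin{equation}\label{end}
g(1)-k=2\alpha(1-z(1)).
\end{equation}
Both sides are nonzero, because a solution analytic at $\rho=1$ is determined by its value there. Since $v(0)=0$, counting the zeros of $v-b_\infty$ shows that $u_1(1)<b_\infty$.

At a zero of $v'$ in $(0,1)$ we have $(1-\rho^2)\rho z'=g-k\ne0$, so this point is a strict local maximum of $|v-b_\infty|$. Hence there is exactly one such point between consecutive zeros of $v-b_\infty$. There is none before the first zero or after the last, because $|v-b_\infty|$ decreases near $0$ and, by (\ref{end}), increases near $1$. Thus \emph{$v'$ has exactly $n$ zeros in $(0,1)$}. We call the first one $\rho_1$.

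\st{Lemma 1.} We have $g\le(1+k)(1-\zeta^2)$ on $(0,1]$. If $\alpha\le1/6$, then $g>1/3$ on $[\rho_1,1]$.

\pf Let a dot denote $\rho\sqrt{1-\rho^2}\,d/d\rho$. By (\ref{gz}),
\[
\dot g=2\zeta g,\qquad \dot\zeta=k-g-\alpha\zeta^2-\frac{\beta\zeta}{\sqrt{1-\rho^2}} .
\]
Wherever $\zeta\ge1$ we have $\dot\zeta\le-g<0$. Since $\zeta(0)=1$, it follows that $\zeta<1$ for $\rho>0$. Consider
\[
E_\gamma=g^\gamma\Bigl(\zeta^2+\frac g{1+\gamma}-\frac k\gamma\Bigr),\qquad
\dot E_\gamma=2g^\gamma\zeta^2\Bigl((\gamma-\alpha)\zeta-\frac\beta{\sqrt{1-\rho^2}}\Bigr).
\]
For $\gamma=\alpha$ this is a multiple of the Lyapunov function in the appendix of \cite{bmw}. We use two other values.

As $k-\alpha=\beta$, the function $E_k$ is nonincreasing. It vanishes at $\rho=0$, which proves the first claim and shows that $|\zeta|<1$.

If $\alpha\le1/6$, then $\frac12+\alpha\le\beta$, so $E_{-1/2}=g^{-1/2}(\zeta^2+2g+2k)$ is nonincreasing too. At $\rho_1$ we have $\zeta=0$ and $k<g\le1+k$. Hence, for $\rho\ge\rho_1$,
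\[
\sqrt g+\frac k{\sqrt g}\le\sqrt{1+k}+\frac k{\sqrt{1+k}} .
\]
This gives $g\ge k^2/(1+k)\ge25/66>1/3$. \done

\st{Lemma 2.} (a) $z\ge0$ on $[0,1]$. (b) $\rho z$ is nondecreasing. (c) $z\ge2-1/\rho$ on $(0,\rho_1]$.

\pf We use the variable $\xi=1/\rho\ge1$, in which (\ref{ss}) reads
\begin{equation}\label{vx}
(\xi^2-1)v_{\xi\xi}+2\alpha\xi v_\xi-\alpha kv+v^p=0 .
\end{equation}
Since $pv^{p-1}=(2+\alpha)g$, the function $F=zv=v+\xi v_\xi/\alpha$ satisfies
\[
\cD F:=(\xi^2-1)F_{\xi\xi}+2(1+\alpha)\xi F_\xi+(2+\alpha)(g-k)F=0 .
\]
For a smooth function $G$ let $W=(\xi^2-1)^{1+\alpha}(F_\xi G-FG_\xi)$. Then
\[
W(1)=0,\qquad W_\xi=-(\xi^2-1)^\alpha F\,\cD G .
\]

(a) Suppose that $F<0$ on a maximal interval $(\xi_a,\xi_b)\subset(1,\infty)$. There $\zeta^2>1-\rho^2$, so $g<2\xi^{-2}$ by Lemma~1. For $G=\xi^{-2-\alpha}$ we get
\[
\cD G=(2+\alpha)\bigl(g-(3+\alpha)\xi^{-2}\bigr)G<0 ,
\]
so $W$ is strictly decreasing on this interval. However, $W(\xi_a)\le0\le W(\xi_b)$. (If $\xi_b=\infty$, then $W\to0$, because $F=O(\xi^{-2-\alpha})$ and $F_\xi=O(\xi^{-3-\alpha})$.) This is a contradiction.

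(b) For $G=\xi^k$ we have $\cD G=(\alpha k\xi^{-2}+(2+\alpha)g)G>0$. Hence $W\le0$, which means that $F/G=\rho zu$ is nondecreasing in $\rho$. By (a), $u$ is nonincreasing, and (b) follows.

(c) By (a) we may assume that $1/2<\rho\le\rho_1$. Take $G=2-\xi$ on $[1,2)$. Since $g-k\le1$, we have $\cD G\le-2(1+\alpha)+2+\alpha<0$, so $F/G$ is nondecreasing in $\xi$. At $\rho_1$ we have $F=v$ and $G\le1$. Therefore $zv\ge(2-\xi)v(\rho_1)\ge(2-\xi)v$. \done

\st{Proposition 1.} On $[0,1]$ we have
\begin{equation}\label{key}
(1-\rho^2)(1-z)\le\tfrac32(1-\rho)+\alpha\rho .
\end{equation}

\pf If $\alpha\ge1/6$, this follows from $z\ge0$ and $\rho^2-\frac43\rho+\frac12>0$.

Let $\alpha<1/6$. We show that $(1+\rho)(1-z)\le3/2$. For $\rho\le1/2$ this follows from Lemma~2(a), and for $1/2\le\rho\le\rho_1$ from Lemma~2(c). It remains to prove that $z>1/4$ on $(\rho_1,1)$.

Suppose not, and let $\rho_2$ be the first point there with $z=1/4$. Then $z'(\rho_2)\le0$, so (\ref{gz}) gives $g(\rho_2)\le\frac14+\frac34(1+\alpha)\le\frac98$. By Lemma~2(b), $z\le\rho_2/(4\rho)$ for $\rho\le\rho_2$. In particular $\rho_1\le\rho_2/4$. Integrating the equation for $g$ we obtain
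\[
g(\rho_2/4)\le\frac98\exp\Bigl(-2\int_{1/4}^1\Bigl(1-\frac1{4s}\Bigr)\frac{ds}s\Bigr)=\frac{9\,e^{3/2}}{128}<\frac13 ,
\]
contrary to Lemma~1. \done

\subsection*{3. Unstable modes}

The function $(T-t)^{-\alpha-\lambda}f(\rho)$ solves the linearization of (\ref{eq}) around the $n$-th self-similar solution if
\begin{equation}\label{mode}
(1-\rho^2)f''+\Bigl(\frac2\rho-2(\lambda+\alpha+1)\rho\Bigr)f'+\bigl(pu_n^{p-1}-(\lambda+\alpha)(\lambda+\alpha+1)\bigr)f=0 .
\end{equation}
We call $\lambda$ an eigenvalue if (\ref{mode}) has a nonzero solution in $C^\infty[0,1]$. A shift of $T$ gives $\lambda=1$ with $f=\alpha u_n+\rho u_n'$.

\st{Theorem 1.} Let $p>5$ and $n\ge0$. There are exactly $n+1$ eigenvalues with $\re\lambda\ge0$. They are real, and can be ordered as
\[
\lambda_1>\dots>\lambda_n>\lambda_{n+1}=1 .
\]
The eigenfunction for $\lambda_1$ has no zero in $[0,1]$.

\medskip\noindent\emph{Remark:} Counting the eigenvalues $\lambda>1$ by the zeros of the time translation mode is a known argument, used for wave maps in \cite{b}. The main point of the theorem is that there are no others.

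\pf Put $\kappa=\lambda-k$, so that $\re\lambda\ge0$ means $\re\kappa\ge-k$. The exponents of (\ref{mode}) at $\rho=1$ are $0$ and $-\kappa$. Hence, for $\re\kappa>-1$, the solutions which are smooth at $\rho=1$ are the multiples of a single solution with $f(1)=1$, and this solution is analytic in $\rho$ and $\kappa$.

The case $n=0$ is known \cite{bct,ds}. The solution regular at the origin is ${}_2F_1(\frac{\lambda-1}2,\frac\lambda2+1+\alpha;\frac32;\rho^2)$. It is analytic at $\rho=1$ only if the series terminates, and for $\re\lambda\ge0$ this means $\lambda=1$, $f=1$.

Let $n\ge1$. In the coordinates $T-t=e^{-s}\cosh y$, $r=e^{-s}\sinh y$, a linear perturbation multiplied by $r$ satisfies
\begin{equation}\label{hyp}
w_{ss}=w_{yy}+Vw,\qquad V=\frac{p\,u_n^{p-1}(\rho)}{\cosh^2y},\qquad \rho=\tanh y .
\end{equation}
The solution $f$ above corresponds to $w=e^{\kappa s}\phi(y)$ with $\phi=\rho f\cosh^{-\kappa}y$, and $\lambda$ is an eigenvalue exactly when $\phi(0)=0$. Let a prime now denote $d/dy$ and put $\chi=\phi'+\kappa\phi$. Then
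\begin{equation}\label{sys}
\phi'=\chi-\kappa\phi,\qquad \chi'=\kappa\chi-V\phi .
\end{equation}
Since $e^{\kappa y}\phi$ is analytic in $e^{-2y}$, we have $\phi=O(e^{-\nu y})$ and $\chi=O(e^{-(\nu+2)y})$, where $\nu=\re\kappa$. Thus $S=\re(\chi\bar\phi)$ is integrable even when $\phi$ grows.

First, we show that
\begin{equation}\label{sign}
\int_0^\infty S\,dy>0\qquad\text{if }\phi(0)=0\text{ and }\nu\ge-k .
\end{equation}
Let $m=(1-e^{-2y})/V$. From (\ref{sys}) we get
\[
\bigl(m|\chi|^2-e^{-2y}|\phi|^2\bigr)'=(m'+2\nu m)|\chi|^2+2(1+\nu)e^{-2y}|\phi|^2-2S .
\]
The differentiated expression vanishes at $y=0$, and it is $O(e^{-2(1+\nu)y})$ at infinity. By Proposition~1,
\[
\frac{m'}{2m}=\frac{1-\rho}{2\rho}+\frac{1-(1-\rho^2)(1-z)}\rho\ge k\ge-\nu .
\]
Integration gives (\ref{sign}). Since $(\im(\chi\bar\phi))'=2S\im\kappa$, it follows that all eigenvalues with $\re\lambda\ge0$ are real.

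Next, for real $\kappa>-1$ write $\phi=\mathcal R\sin\Theta$ and $\chi=\mathcal R\cos\Theta$ with $\Theta\to\pi/2$ as $y\to\infty$. Let $\vartheta(\kappa)$ be the value of $\Theta$ at $y=0$. At every zero of $\phi$ we have $\Theta'=1$. Thus $\vartheta<\pi$, and $\phi$ has more than $j$ zeros in $[0,\infty)$ if and only if $\vartheta\le-j\pi$. Differentiating (\ref{sys}) in $\kappa$ gives $(\chi\phi_\kappa-\phi\chi_\kappa)'=-2S$, hence
\[
\mathcal R(0)^2\,\frac{d\vartheta}{d\kappa}=2\int_0^\infty S\,dy .
\]
By (\ref{sign}), on $[-k,\infty)$ the function $\vartheta$ takes each value in $\pi\mathbb Z$ at most once, and crosses it upwards.

For $\lambda=1$ the eigenfunction is a multiple of $\rho^{k}v'$, so $\vartheta(\alpha)=-n\pi$. For $\kappa>\sup\sqrt V$ the function $\phi$ has no zeros, so $\vartheta>0$. Hence there are exactly $n$ eigenvalues greater than $1$. The largest has $\vartheta=0$, so its eigenfunction has no zero.

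Finally, an eigenvalue in $[0,1)$ would force $\vartheta(-k)\le-(n+1)\pi$. Then, for $\lambda=0$, the function $\phi$ would have at least $n+2$ zeros in $0\le\rho<1$. To exclude this, put $1/\rho=\cosh\sigma$. Equation (\ref{vx}) becomes
\[
v_{\sigma\sigma}-\beta\coth\sigma\,v_\sigma-\alpha kv+v^p=0 ,
\]
and for $\lambda=0$ the function $F=\rho^\alpha f$ solves its linearization. With $G=v_\sigma$ we find
\[
\frac d{d\sigma}\,\frac{F_\sigma G-FG_\sigma}{\sinh^\beta\sigma}=\frac{\beta\,FG}{\sinh^{2+\beta}\sigma}.
\]
Since $\beta>0$, Sturm's argument gives a zero of $G$ strictly between any two consecutive zeros of $\phi$. This includes a possible zero at $\rho=0$, because in that case $F$, $G$ and their derivatives tend to zero as $\sigma\to\infty$. So $v'$ would have $n+1$ zeros in $(0,1)$, whereas it has $n$. \done

\subsection*{4. Dynamics in the past light cone}

Extend $\Phi$ evenly to $r<0$ and let $\psi=(\partial_t+\partial_r)(r\Phi)$. Equation (\ref{eq}) is equivalent to
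\begin{equation}\label{tr}
(\partial_t-\partial_r)\psi=rN(\Phi),\qquad \Phi=A\psi:=\frac1{2r}\int_{-r}^r\psi\,dr' .
\end{equation}
By a solution we mean a continuous $\psi$ which satisfies (\ref{tr}) along characteristics. The even and odd parts of $\psi$ are $\partial_r(r\Phi)$ and $r\Phi_t$. We therefore identify Cauchy data with a function $\psi$ on the line. Its $L^2$ norm is a multiple of the $\dot H^1\times L^2$ norm of the data.

We shall also use Kirchhoff's formula $\Phi=\Phi_{\rm free}+\Box^{-1}N(\Phi)$. Here $|\Phi_{\rm free}|$ is bounded by the initial supremum of $|\psi|$, and $\Box^{-1}$ integrates a positive kernel over the surface of the past light cone.

Given an initial time $t_0$ and $T>t_0$, let $K_T=\{t_0\le t<T,\ |r|\le T-t\}$. Put $\tau=\ln\frac{T-t_0}{T-t}$ and $\psi=(T-t)^{-\alpha}\Psi(\tau,\rho)$. In $K_T$ equation (\ref{tr}) becomes
\begin{equation}\label{flow}
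\Psi_\tau=L_0\Psi+\cN(\Psi),\qquad L_0=(1-\rho)\partial_\rho-\alpha,\qquad \cN(\Psi)=\rho N(A\Psi).
\end{equation}
The initial value is $\psi^T(\rho)=(T-t_0)^\alpha\psi(t_0,(T-t_0)\rho)$. Unless stated otherwise, $t_0=0$. The profile $u_n$ gives the equilibrium
\[
\Psi_n=(\rho u_n)'+\rho(\alpha u_n+\rho u_n'),\qquad A\Psi_n=u_n .
\]
We say that a solution \emph{blows up at $(T,0)$ with profile $u_n$} if it exists in $K_T$ and $\Psi(\tau)\to\Psi_n$ uniformly, at an exponential rate. In that case $(T-t)^\alpha\Phi=u_n(\rho)+O((T-t)^\omega)$ in $K_T$ for some $\omega>0$.

We work in $C[-1,1]$ with the supremum norm. The free semigroup is
\[
e^{\tau L_0}\Psi(\rho)=e^{-\alpha\tau}\Psi\bigl(1-(1-\rho)e^{-\tau}\bigr),
\]
and its norm on each $C^j[-1,1]$ is $e^{-\alpha\tau}$. Since $\rho\,\partial_\rho A\Psi=\frac12(\Psi(\rho)+\Psi(-\rho))-A\Psi$, the map $\cN$ sends bounded sets of $C^j$ to bounded sets of $C^{j+1}$ for $j\le2$. Duhamel's formula now gives a $C^2$ local semiflow $\cS_\tau$ with two properties.

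\begin{itemize}
\item[(F1)] An orbit continues and remains bounded as long as $A\Psi$ is bounded. It tends to $0$ if $A\Psi$ does. Small data satisfy $\|\cS_\tau\Psi\|\le2e^{-\alpha\tau}\|\Psi\|$. Hence the basin of attraction of $0$ is open, and it consists of the data for which $\Phi$ exists and is bounded in $K_T$.
\item[(F2)] A bounded orbit is bounded in $C^3$ if it starts in $C^3$, or if it is defined for all large negative $\tau$. In the latter case $\Psi(\tau)=\int_0^\infty e^{\tau'L_0}\cN(\Psi(\tau-\tau'))\,d\tau'$.
\end{itemize}

\st{Lemma 3.} Let $D$ be the part of $\{t_0\le t\le t_1,\ r\ge0\}$ where $t+r\le T$, or the part where $t+r\ge T$. Let $\Phi,\psi$ be continuous on $D$, let $q\ge0$ be locally bounded, and suppose that
\[
(\partial_t-\partial_r)\psi\ge rq\Phi,\qquad (\partial_t+\partial_r)(r\Phi)=\psi
\]
in the integrated sense. Assume that $\Phi,\psi\ge0$ at $t=t_0$. In the second case assume also that $\Phi\ge0$ on $t+r=T$. Then $\Phi,\psi\ge0$ in $D$.

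\pf We may restrict $D$ to $t+r\le\eta$ for an arbitrary $\eta$. Let $m(t)$ be the maximum of the negative part of $\psi$ up to time $t$. Integrate the second equation backwards until the ray meets the axis or the boundary. This gives $\Phi\ge-m(t)$. The first inequality then gives $m(t)\le C\int_{t_0}^tm$, so $m=0$. \done

Write $\Psi\succeq0$ if $\Psi\ge0$ and $A\Psi\ge0$ on $[0,1]$. Write $\Psi\succ0$ if both inequalities are strict; this is an open condition. Since $N$ is increasing, Lemma~3 shows that $\cS_\tau$ and its linearizations preserve this order, and that solutions can be compared with sub- and supersolutions. The formula in (F2) gives $\Psi_n\succ0$.

Let $L=L_0+\cN'(\Psi_n)$. The operator $\cN'(\Psi_n)\Psi=\frac p2u_n^{p-1}\int_{-\rho}^\rho\Psi$ maps $C^j$ to $C^{j+1}$ for all $j$, and in particular it is compact. Therefore $e^{\tau L}$ has essential growth bound at most $-\alpha$. Consequently the spectrum of $L$ in $\re\lambda\ge0$ consists of finitely many eigenvalues of finite multiplicity, and $e^{\tau L}$ decays exponentially on the complementary spectral subspace \cite[IV.2.12 and V.3.1]{en}.

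For $\re\lambda\ge0$ the resolvent $(\lambda-L_0)^{-1}=\int_0^\infty e^{-\lambda\tau}e^{\tau L_0}d\tau$ preserves each $C^j$, so generalized eigenvectors are smooth. Thus $\Psi\mapsto A\Psi$ identifies the eigenvectors of $L$ with the eigenfunctions of Theorem~1.

These eigenvalues are algebraically simple. Indeed, a Jordan chain would give a solution $e^{\kappa s}(s\phi+\tilde\phi)$ of (\ref{hyp}) with $\kappa\ge\alpha$, $\tilde\phi(0)=0$ and $\tilde\phi,\tilde\phi'=O(ye^{-\kappa y})$. Then $\tilde\phi''+(V-\kappa^2)\tilde\phi=2\kappa\phi$, and integrating against $\phi$ gives $\phi=0$.

Let $\pi_1,\dots,\pi_{n+1}$ be the corresponding spectral coordinates. Let $\Xi$ be the eigenvector for $\lambda_1$ with $A\Xi>0$. From $\Xi=(\lambda_1-L_0)^{-1}\cN'(\Psi_n)\Xi$ we see that $\Xi\succ0$. Moreover,
\begin{equation}\label{dom}
e^{-\lambda_1\tau}e^{\tau L}\to\pi_1(\cdot)\,\Xi\quad\text{in norm},\qquad\quad \pi_1(\Psi_n)>0 .
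\end{equation}
The inequality follows from the limit, because $\Psi_n\succeq c\,\Xi$ for some $c>0$ and $e^{\tau L}$ preserves the order.

The equilibrium $\Psi_n$ is hyperbolic, so the stable manifold theorem applies \cite{cl}. It gives a $C^1$ map $h$ from a neighborhood of $\Psi_n$ to $\mathbb R^{n+1}$, with $h(\Psi_n)=0$ and $dh(\Psi_n)=(\pi_1,\dots,\pi_{n+1})$, and a number $\omega>0$ such that
\begin{equation}\label{sm}
h(\Psi)=0\quad\Longrightarrow\quad\|\cS_\tau\Psi-\Psi_n\|\le Ce^{-\omega\tau}\|\Psi-\Psi_n\|\quad(\tau\ge0).
\end{equation}
Take $R>1$ such that $u_n$ is analytic on $[-R,R]$. For $T$ near $1$, the map $(\psi,T)\mapsto\psi^T$ is $C^1$ from $C^1[-R,R]\times\mathbb R$ to $C[-1,1]$. Its $T$-derivative at $(\Psi_n,1)$ is $\alpha\Psi_n+\rho\Psi_n'$, the eigenvector for $\lambda=1$. Solving the last component of $h(\psi^T)=0$ for $T$ leaves $n$ independent conditions on $\psi$, and we obtain:

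\st{Corollary.} There is a $C^1$ submanifold of codimension $n$ in $C^1[-R,R]$, passing through $\Psi_n$, whose elements blow up with profile $u_n$.

\medskip
The next two lemmas are not perturbative.

\st{Lemma 4.} If $\Phi\ge0$ solves (\ref{eq}) in a cylinder $|t-t_1|\le d$, $r\le d$, then its minimum there is at most $Cd^{-\alpha}$, where $C=C(p)$.

\pf By scaling we may take $d=1$. For a fixed cutoff function $0\le\varphi\le1$,
\[
\int\Phi^p\varphi^4=\int\Phi\,\Box(\varphi^4)\le C\int\Phi\varphi^2\le C\Bigl(\int\Phi^p\varphi^4\Bigr)^{1/p}.
\]
Hence $\int\Phi^p\varphi^4\le C$. \done

\st{Lemma 5.} Suppose that $\Psi^*\succeq0$ and $\cS_\tau\Psi^*\to\Psi_n$.

(a) If $0\preceq\Psi\preceq\theta\Psi^*$ with $0<\theta<1$, then $\cS_\tau\Psi\to0$.

(b) If $\Psi\succeq\theta\Psi^*$ with $\theta>1$, then the orbit of $\Psi$ ends at a finite $\tau$.

\pf Let $\Phi$, $\Phi^*$ and $\Phi_n$ be the corresponding solutions in $K_T$.

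(a) The function $\theta\Phi^*$ is a supersolution, so $0\le\Phi\le\theta\Phi^*$ and the orbit is global. Let $\bar\theta=\limsup_{t\to T}\max_r\Phi/\Phi_n$. Then $\bar\theta\le\theta<1$. If $\theta'>\bar\theta$, then $\Phi\le\theta'\Phi_n$ after some time. Apply Kirchhoff's formula to $\Phi$ and $\Phi_n$ from that time on. The free parts are bounded, so $\Phi\le\theta'^p\Phi_n+O(1)$. Hence $\bar\theta\le\bar\theta^p$, so $\bar\theta=0$, and (F1) applies.

(b) Suppose that the orbit is global. Now $\Phi\ge\theta\Phi^*$. By the same argument, $\underline\theta=\liminf_{t\to T}\min_r\Phi/\Phi_n$ satisfies $\underline\theta>1$ and $\underline\theta\ge\underline\theta^p$. So $\underline\theta=\infty$, which contradicts Lemma~4. \done

\subsection*{5. The threshold for blowup}

Let $X$ be the space of $\psi\in C^1(\mathbb R)$ with finite norm $\sup(1+|r|)^k(|\psi|+|\psi'|)$. Since $k>1/2$, these data have finite energy. We shall require that, far from the origin, the data lie below the static solution in the sense that
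\begin{equation}\label{ext}
|A\psi(r)|<\Phi_\infty(r),\qquad |\psi(r)|<k\,\Phi_\infty(r).
\end{equation}
We know that $u_1(1)<b_\infty$, and (\ref{end}) gives $\Psi_1(1)=g(1)u_1(1)\in(0,kb_\infty)$. So we can fix $R>1$ such that $\Psi_1$ satisfies (\ref{ext}) on $[1/R,R]$. Define
\[
\cU=\bigl\{\psi\in X:\ \|\psi-\Psi_1\|_{C^1[-R,R]}<\delta,\ \text{ and (\ref{ext}) holds for }r\ge1/R\bigr\}.
\]
This set is open, because $k>\alpha$. It contains smooth compactly supported data equal to $\Psi_1$ on $[-R,R]$. To get them, cut off $\Phi$ and $\psi|_{r>0}$ just beyond $R$ and recover $\Phi_t$ from these two functions.

From now on $L$, $\Xi$ and $\lambda=\lambda_1>1$ refer to $u_1$. Our main result is the following.

\st{Theorem 2.} Let $p>5$ and let $\delta$ be small. There are $C^1$ functions $a,T:\cU\to(0,\infty)$, with $da\ne0$ and $\{a=1\}$ nonempty, such that the solution with data $\psi\in\cU$ behaves as follows.
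\begin{itemize}
\item[(i)] If $a<1$, it exists for all $t\ge0$, it is $O((1+t+r)^{-k})$, and it scatters in $\dot H^1\times L^2$.
\item[(ii)] If $a=1$, it exists on $[0,T)\times\mathbb R^3$ and blows up at $(T,0)$ with profile $u_1$. Outside $K_T$ it satisfies $|\Phi|\le\Phi_\infty$.
\item[(iii)] If $a>1$, it blows up at a point $(T',0)$, $T'<T$, with the constant profile $u_0$.
\end{itemize}
Moreover, there are constants $C_\pm>0$, independent of the data, with the following property. Let $\psi_s$ be any $C^1$ curve in $\cU$ along which $a=1$ and $da/ds>0$ at $s=0$. Then there is $c_*>0$ such that the solutions $\Phi_s$ satisfy
\begin{equation}\label{laws}
\lim_{s\uparrow0}\,|c_*s|^{\alpha/\lambda}\sup_{t\ge0,\,r\ge0}|\Phi_s|=C_-,\qquad\quad
\lim_{s\downarrow0}\frac{T(\psi_0)-T'(\psi_s)}{(c_*s)^{1/\lambda}}=C_+ .
\end{equation}

\noindent\emph{Remark:} The theorem concerns radial data near those of $u_1$; we do not claim that the whole threshold has this form. In (iii), $(T',0)$ is the first singular point on the axis. We say nothing about singular points at spacelike separation from it.

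\medskip
The proof occupies the rest of the paper. We define $a$ and $T$, both close to $1$, by
\[
h(\psi^T/a)=0 ,
\]
where $h$ belongs to $\Psi_1$. The implicit function theorem applies, because $\pi_1(\Psi_1)\ne0$ and the $T$-derivative is the eigenvector for the eigenvalue $1$. By local uniqueness, $a(\theta\psi)=\theta a(\psi)$ for $\theta$ near $1$, so $da\ne0$. We have
\begin{equation}\label{amp}
\psi^T=a\Psi^*,\qquad a=1+O(\delta),\qquad \Psi^*\succ0,\qquad \|\cS_\tau\Psi^*-\Psi_1\|\le C\delta e^{-\omega\tau}.
\end{equation}

Next we construct the two orbits which leave $\Psi_1$ along $\pm\Xi$. Let $Q(\Upsilon)=\cN(\Psi_1+\Upsilon)-\cN(\Psi_1)-\cN'(\Psi_1)\Upsilon$, which is $O(\|\Upsilon\|^2)$. By (\ref{dom}), $\|e^{\tau L}\|\le Ce^{\lambda\tau}$. Hence, for small real $\epsilon$, the equation
\[
\Upsilon(\sigma)=\epsilon e^{\lambda\sigma}\Xi+\int_{-\infty}^\sigma e^{(\sigma-\sigma')L}Q(\Upsilon(\sigma'))\,d\sigma',\qquad\sigma\le0,
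\]
has a unique small solution in the norm $\sup e^{-\lambda\sigma}\|\Upsilon(\sigma)\|$, and this solution is $C^1$ in $\epsilon$. By uniqueness, a change of $|\epsilon|$ amounts to a shift of $\sigma$. We obtain two orbits with
\begin{equation}\label{pm}
\Psi^\pm(\sigma)=\Psi_1\pm e^{\lambda\sigma}\Xi+O(e^{2\lambda\sigma}),\qquad
\partial_\sigma\Psi^\pm=\pm\lambda e^{\lambda\sigma}(\Xi+o(1))\qquad(\sigma\to-\infty).
\end{equation}
Let $\Phi^\pm$ be the corresponding solutions of (\ref{eq}), with vertex at the origin and $t=-e^{-\sigma}$.

\st{Proposition 2.} There is a continuous function $c=\pi_1(\Psi_1)+O(\delta)$ on $\cU$ with the following property. Define $\tau_a$ by $c\,|a-1|e^{\lambda\tau_a}=1$. Then
\[
\cS_{\tau_a+\sigma}\psi^T\to\Psi^\pm(\sigma)\qquad\text{as }a\to1^\pm ,
\]
uniformly for $\psi\in\cU$ and for $\sigma$ in compact subsets of the interval of existence of $\Psi^\pm$.

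\pf By (\ref{amp}), the linearization along $\cS_\tau\Psi^*$ is $L+B(\tau)$ with $\|B(\tau)\|\le C\delta e^{-\omega\tau}$. By Gronwall's inequality, its propagator from $\tau'$ to $\tau$ is bounded by $Ce^{\lambda(\tau-\tau')}$. Let $Y$ solve this linear equation with $Y(0)=\Psi^*$. Duhamel's formula and (\ref{dom}) give, uniformly in $\cU$,
\[
e^{-\lambda\tau}Y(\tau)\to c\,\Xi,\qquad c=\pi_1(\Psi^*)+\int_0^\infty e^{-\lambda\tau}\pi_1(B(\tau)Y(\tau))\,d\tau .
\]
As long as $|a-1|e^{\lambda\tau}$ is below a fixed small constant, the propagator bound and a continuity argument give
\[
\cS_\tau(a\Psi^*)=\cS_\tau\Psi^*+(a-1)Y(\tau)+O\bigl((a-1)^2e^{2\lambda\tau}\bigr).
\]
Hence there is $\sigma_1$ such that, for $\sigma\le\sigma_1$,
\[
\cS_{\tau_a+\sigma}\psi^T=\Psi^\pm(\sigma)+O(e^{2\lambda\sigma})+o(1)\qquad(a\to1^\pm),
\]
where $o(1)$ is locally uniform in $\sigma$. On an interval $[\sigma',\sigma]$ with $\sigma\le\sigma_1$, the integrals of the distances of both orbits from $\Psi_1$ are therefore at most $C+o(1)$. By Gronwall's inequality, their difference grows on this interval by a factor at most $Ce^{\lambda(\sigma-\sigma')}$. So the upper limit of the difference at $\sigma$ is at most $Ce^{\lambda(\sigma+\sigma')}$. Letting $\sigma'\to-\infty$ proves the claim for $\sigma\le\sigma_1$. For later $\sigma$ it follows from continuous dependence on the data. \done

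In the original variables, Proposition~2 says that the rescaled solutions
\begin{equation}\label{resc}
\Phi_\ell(t,r)=\ell^\alpha\Phi(T+\ell t,\ell r),\qquad \ell=T\bigl(c\,|a-1|\bigr)^{1/\lambda},
\end{equation}
converge to $\Phi^\pm$ in the past light cone of the origin, as long as $\Psi^\pm$ exists.

\subsection*{6. Blowup above the threshold}

By (\ref{pm}) and $\Xi\succ0$ we can fix $\sigma_0$ and $\theta>1$ such that $\Psi^+(\sigma)\succ0$ for $\sigma\le\sigma_0$ and
\begin{equation}\label{plus}
\Psi^+(\sigma_0)\succ\theta\Psi_1,\qquad \partial_\sigma\Psi^+(\sigma_0)\succ0 .
\end{equation}
In this section the initial time is $t_0=-e^{-\sigma_0}$. For $\eta\in(t_0,0]$, let $\psi_+^\eta$ be the data of $\Phi^+$ at time $t_0$, written in the similarity variables with vertex $(\eta,0)$.

Consider the set of $\eta$ for which $\cS_\tau\psi_+^\eta\to0$. By (F1) it is a relatively open interval which contains all $\eta$ near $t_0$. By (\ref{plus}) and Lemma~5(b) it contains no $\eta$ near $0$. So it equals $(t_0,t_*)$ for some $t_*<0$. In the open cone $t+r<t_*$ the solution $\Phi^+$ is nonnegative and, by (F2), of class $C^3$.

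\st{Proposition 3.} The orbit $\cS_\tau\psi_+^{t_*}$ is global and converges to $\Psi_0$.

\pf We write $\Phi$ for $\Phi^+$. First we bound the gradient. The function $Z=-(\alpha+t\partial_t+r\partial_r)\Phi$ solves the linearized equation, and so does the derivative $\partial_e\Phi$ in any unit direction $e\in\mathbb R^3$. The data of $Z$ correspond to $\partial_\sigma\Psi^+(\sigma_0)\succ0$. By comparison with a constant, the free part of $Z$ has a positive lower bound. The free part of $\partial_e\Phi$ is bounded. So for large $C_1$ the free part of $C_1Z-\partial_e\Phi$ is nonnegative for all $e$. Iterating Kirchhoff's formula we get
\[
|\nabla\Phi|\le C_1Z\le C_1\bigl(|t|\Phi_t+r|\nabla\Phi|\bigr)\qquad(t_0\le t<t_*-r).
\]
Near the vertex we have $C_1r\le1/2$. Hence, for all $t$ close to $t_*$,
\begin{equation}\label{grad}
|\nabla\Phi|\le C_2\Phi_t\qquad(r<t_*-t).
\end{equation}

Next we bound the blowup rate. By (\ref{grad}), $\Phi(t',r')\ge\Phi(t,0)$ at all points of the cone with $C_2r'\le t'-t$. These points include a cylinder of size comparable to $t_*-t$, so Lemma~4 gives $\Phi(t,0)\le C(t_*-t)^{-\alpha}$. After increasing $C$, this holds for all $t<t_*$. By (\ref{tr}), $\psi$ increases along incoming rays, and $\psi=\Phi$ on the axis. Therefore $\psi(t,r)\le C(t_*-t-r)^{-\alpha}$ for $r\ge0$. Integrating along the outgoing ray from the axis, and using $\alpha<1$, we get
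\[
0\le\Phi(t,r)\le\frac C{2r}\int_{t-r}^{t+r}(t_*-t')^{-\alpha}dt'\le C'(t_*-t)^{-\alpha}.
\]
By (F1) and (F2), the orbit of $\psi_+^{t_*}$ is global and bounded in $C^3$. Its $\omega$-limit set $\Omega$ is thus compact in $C^2$. It does not contain $0$, because $\psi_+^{t_*}$ is not in the basin of $0$.

Finally we identify $\Omega$. Each of its points lies on an orbit in $\Omega$ defined for all real $\tau$. This orbit gives a solution $\tilde\Phi\ge0$ in $\{t<0,\ r\le-t\}$ which satisfies (\ref{grad}), and whose derivatives of order $j\le2$ are $O(|t|^{-\alpha-j})$. Let $w$ be a linear combination of first derivatives of $\tilde\Phi$. Sending the initial time in Kirchhoff's formula to $-\infty$, we obtain
\begin{equation}\label{ret}
w(t,x)=\frac p{4\pi}\int_{\mathbb R^3}\frac{(\tilde\Phi^{p-1}w)(t-|x-x'|,x')}{|x-x'|}\,dx' .
\end{equation}

Suppose that $\tilde\Phi_t=0$ at some point. By (\ref{ret}) and (\ref{grad}), all first derivatives of $\tilde\Phi^p$ vanish on the surface of the past light cone of this point. Since $\tilde\Phi\to0$ as $t\to-\infty$, it follows that $\tilde\Phi=0$ on this surface. Since $\tilde\Phi_t\ge0$, it also vanishes inside. Then the orbit tends to $0$ as $\tau\to-\infty$, contrary to $0\notin\Omega$. Hence $\tilde\Phi_t>0$ and $\tilde\Phi>0$ everywhere.

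By compactness of $\Omega$, the scale-invariant ratio $|\nabla\tilde\Phi|/\tilde\Phi_t$ attains a maximum $M$ over all these solutions and all points. Take a maximizing solution and point. For a suitable $e$, the function $w=M\tilde\Phi_t-\partial_e\tilde\Phi\ge0$ vanishes at that point. By (\ref{ret}) it vanishes on the whole surface of its past light cone. This surface meets the plane $x\cdot e=0$, where $\partial_e\tilde\Phi=0$ by spherical symmetry. Hence $M=0$.

So every $\tilde\Phi$ depends on $t$ only. As $\tilde\Phi$ and $\tilde\Phi_t$ vanish at $t=-\infty$, we have $\tilde\Phi=b_0(t_1-t)^{-\alpha}$ with $t_1\ge0$. Since $0\notin\Omega$, we must have $t_1=0$. Thus $\Omega=\{\Psi_0\}$. \done

\pf[Proof of Theorem 2(iii):] Apply (\ref{dom}) and (\ref{sm}) with $n=0$. By the implicit function theorem, every $\Psi$ in a neighborhood $\mathcal O$ of $\Psi_0$ is $a_0(\Psi)$ times a positive element of the stable manifold of $\Psi_0$, where $a_0$ is continuous. By Lemma~5, its orbit tends to $0$, tends exponentially to $\Psi_0$, or ends at a finite $\tau$, according as $a_0<1$, $a_0=1$ or $a_0>1$.

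By Proposition~3 there is $\tau_1$ such that $\cS_{\tau_1}\psi_+^\eta\in\mathcal O$ for $|\eta-t_*|\le\epsilon$, provided $\epsilon$ is small. At $\eta=t_*-\epsilon$ we have $a_0<1$ by the definition of $t_*$. At $\eta=t_*+\epsilon$ we have $a_0>1$, since $\Phi^+(t,0)\to\infty$ as $t\to t_*$.

By Proposition~2, these three properties persist when $\Phi^+$ is replaced by $\Phi_\ell$ and $a-1>0$ is small. The intermediate value theorem gives an $\eta$ with $a_0=1$. Hence $\Phi_\ell$ blows up with profile $u_0$ at $(\eta,0)$, where $|\eta-t_*|<\epsilon$. Since $a-1=O(\delta)$, this proves (iii) after decreasing $\delta$. As $\epsilon$ is arbitrary, we also get
\begin{equation}\label{time}
T-T'=(|t_*|+o(1))\,\ell\qquad(a\to1^+).
\end{equation}
\done

\subsection*{7. Behavior outside the past light cone}

It is here that the inequality $u_1(1)<b_\infty$ matters. It allows us to use a barrier which equals $\Phi_\infty$ outside a future light cone and is constant in space inside it.

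\st{Proposition 4.} Let $\psi\in X$ satisfy (\ref{ext}) for $r\ge T$. Suppose that the solution exists in $K_T$ and that $|\Phi|\le\Phi_\infty$ on $r=T-t$.

(a) The solution exists on $[0,T)\times\mathbb R^3$, and $|\Phi|\le\Phi_\infty$ outside $K_T$.

(b) Suppose also that $|\Phi|\le b_\infty\epsilon^{-\alpha}$ in $K_T$ for some $\epsilon\in(0,T)$. Then the solution is global, it is $O((1+t+r)^{-k})$, it scatters, and
\begin{equation}\label{bar}
|\Phi|\le b_\infty d^{-\alpha}\quad\text{for }t+r\ge T,\qquad\text{where }d=\max(r,\,t-T+\epsilon).
\end{equation}

\pf Since $(p-1)k>2$, equation (\ref{tr}) is locally solvable for continuous data which are $O(|r|^{-k})$. The solution continues as long as $(1+r)^k|\Phi|$ stays bounded. So it is enough to prove the bounds on the interval of existence. We start with (b).

In the region $t+r\ge T$ we have $d\ge\epsilon/2$. For $\gamma\in\{\alpha,k\}$ put
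\[
\bar\psi_\gamma=(\partial_t+\partial_r)(rd^{-\gamma})=d^{-\gamma}(1-\gamma r/d).
\]
This function is continuous. Its derivative $(\partial_t-\partial_r)\bar\psi_\gamma$ equals $\gamma(1-\gamma)rd^{-\gamma-2}$ where $d=r$, and $\gamma(1+\gamma)rd^{-\gamma-2}$ elsewhere. For both values of $\gamma$ we have $\gamma(1-\gamma)=\alpha k$, so
\begin{equation}\label{super}
(\partial_t-\partial_r)\bar\psi_\gamma\ge r\,\frac{\alpha k}{d^2}\,d^{-\gamma}.
\end{equation}

For $\gamma=\alpha$ this says that $b_\infty d^{-\alpha}$ is a supersolution of (\ref{tr}). By (\ref{ext}) it dominates the data of $\pm\Phi$ at $t=0$. It dominates $|\Phi|$ on $r=T-t$, because there either $d=r$ or $d\le\epsilon$. Lemma~3 gives (\ref{bar}).

It follows that $|\Phi|^{p-1}\le\alpha kd^{-2}$ for $t+r\ge T$. By (\ref{super}) with $\gamma=k$, we may apply Lemma~3 to $Cd^{-k}\mp\Phi$ with $q=|\Phi|^{p-1}$. Its initial and boundary conditions hold for large $C$, since $\psi\in X$ and $\Phi$ is bounded in $K_T$. Hence the solution is global and $|\Phi|\le C(1+t+r)^{-k}$.

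By (\ref{tr}), we now have $|\frac d{dt}\psi(t,\eta-t)|\le C(1+t+|\eta|)^{1-pk}$ for all real $\eta$. Since $pk-2>k>1/2$, the function $\psi(t,\cdot-t)$ converges in $L^2(\mathbb R)$ as $t\to\infty$. This is scattering in $\dot H^1\times L^2$.

For (a), apply the same two comparisons for $t\le T-\epsilon$, where $d=r$, and let $\epsilon\to0$. \done

\pf[Proof of Theorem 2(i) and (ii):] Let $a\le1$. By (\ref{amp}) and comparison, $0\preceq\cS_\tau\psi^T\preceq\cS_\tau\Psi^*$. So the solution exists in $K_T$, and on $r=T-t$ it satisfies
\[
0\le\Phi\le(u_1(1)+C\delta)\,r^{-\alpha}<\Phi_\infty .
\]
If $a=1$, then (\ref{amp}) and Proposition~4(a) give (ii). If $a<1$, then $\Phi$ is bounded in $K_T$ by Lemma~5(a) and (F1), and Proposition~4(b) gives (i). \done

\subsection*{8. Near-threshold asymptotics}

It remains to prove (\ref{laws}). Along the curve $\psi_s$, the scale in (\ref{resc}) satisfies
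\[
\ell=(1+o(1))\,|c_*s|^{1/\lambda},\qquad c_*=\Bigl(T^\lambda c\,\frac{da}{ds}\Bigr)\Big|_{s=0}.
\]
Since $\lambda>1$, we have $T(\psi_s)-T(\psi_0)=O(s)=o(\ell)$. Hence (\ref{time}) gives the second law, with $C_+=|t_*|$.

For the first law we show that, as $a\to1^-$, the functions $\Phi_\ell$ converge on all of spacetime. By (\ref{pm}), for $\sigma$ very negative we have $0\preceq\Psi^-(\sigma)\preceq\theta\Psi_1$ with some $\theta<1$. Lemma~5(a) gives $\Psi^-(\sigma)\to0$ as $\sigma\to\infty$. Apply Proposition~2 at a fixed large $\sigma$, and after that time use the small data bound in (F1). Together with $0\preceq\cS_\tau\psi^T\preceq\cS_\tau\Psi^*$, this gives $0\le\Phi_\ell\le C(1+|t|)^{-\alpha}$ in the past light cone of the origin. We can therefore use (\ref{bar}) with $\epsilon$ a fixed multiple of $\ell$. We obtain
\begin{equation}\label{unif}
|\Phi_\ell(t,r)|\le C(1+|t|+|r|)^{-\alpha}\qquad(t\ge-T/\ell),
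\end{equation}
with $C$ independent of $\ell$.

The rescaled equation (\ref{tr}) reads
\begin{equation}\label{int}
\psi_\ell(t,r)=O(\ell^\alpha)+\int_{-T/\ell}^t(r+t-t')\,N\bigl(\Phi_\ell(t',r+t-t')\bigr)\,dt' .
\end{equation}
By (\ref{unif}) the integrand is $O((1+|t'|)^{-1-\alpha})$. So the functions $\psi_\ell$ are uniformly bounded, which means that the functions $r\Phi_\ell$ are uniformly Lipschitz. Every sequence has a subsequence along which $r\Phi_\ell$ converges locally uniformly. By (\ref{int}), $\psi_\ell$ and $\Phi_\ell=A\psi_\ell$ then converge locally uniformly too. The limit equals $\Phi^-$ for $t+|r|<0$. It satisfies (\ref{unif}), and it satisfies (\ref{int}) with lower limit $-\infty$ and no error term.

This limit is unique. Indeed, let $\Phi$ and $\hat\Phi$ be two limits, and put
\[
m(\eta)=\sup\{\,r|\Phi-\hat\Phi|:\ r\ge0,\ t+r\le\eta\,\}.
\]
The difference $r(\Phi-\hat\Phi)$ is the integral of $\psi-\hat\psi$ along an outgoing ray which starts on the axis or on $t+r=0$. In particular $m$ is finite. By (\ref{unif}) and (\ref{int}),
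\[
|\psi-\hat\psi|(t,r)\le Cm(t+r)\int_{\mathbb R}\frac{dt'}{(1+|t'|)^2}\qquad(r\ge0).
\]
Hence $m(\eta)\le C\int_0^\eta m$, and so $m=0$.

Thus $\Phi^-$ extends to a bounded solution on all of spacetime, which does not depend on the data, and $\Phi_\ell\to\Phi^-$ locally uniformly. In view of (\ref{unif}),
\[
\ell^\alpha\sup|\Phi|=\sup|\Phi_\ell|\to\max|\Phi^-|=:C_->0 .
\]
This is the first law in (\ref{laws}), and the proof of Theorem~2 is complete. \done

\noindent\emph{Remark:} For $p=7$ the value $\lambda\approx11.6442$ computed in \cite{bct} gives the exponents $\alpha/\lambda\approx0.0286$ and $1/\lambda\approx0.0859$. No numerical input is used in the proofs.

\end{document}
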